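\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\QI}{\mathrm{QI}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}

\begin{document}

\title[Extensions of free groups with many quasi-isometries]{Convex cocompact extensions of free groups can have uncountable quasi-isometry groups}
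\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Farb and Mosher proved that a hyperbolic extension of a closed surface group by a nonabelian free group has finite index in its quasi-isometry group. We show that the analogous statement for extensions of the free group $F_N$ is false, even when the monodromy is a convex cocompact subgroup of $\Out(F_N)$. Our examples have uncountable quasi-isometry groups, infinite index in their commensurators, and infinitely many virtual fibrations. They include mapping tori of atoroidal, fully irreducible automorphisms in every rank $N\ge 32$.
\end{abstract}

\maketitle

\section{Introduction}
Fix a free group $F=F_N$ of rank $N\ge3$. A finitely generated subgroup $\Gamma\le\Out(F)$ determines an extension
$$1\to F\to E_\Gamma\overset{p}{\to}\Gamma\to1,$$
where $E_\Gamma$ is the preimage of $\Gamma$ in $\Aut(F)$. In the same way, a subgroup of the mapping class group of a closed hyperbolic surface $S$ determines an extension of $\pi_1(S)$. We are interested in the quasi-isometry group $\QI(E)$ and the abstract commensurator $\Comm(E)$ of such an extension $E$.

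For surfaces, these groups were computed by Farb and Mosher \cite{FM} whenever $E$ is hyperbolic and $\Gamma$ is free of rank at least $2$. In that case every quasi-isometry of $E$ coarsely preserves the cosets of $\pi_1(S)$, the groups $\QI(E)$ and $\Comm(E)$ coincide, and both contain $E$ with finite index. The first of these statements has been extended to many groups with a normal or commensurated Poincar\'e duality subgroup \cite{MSW,Margolis}.

These arguments do not apply to a free fiber, although hyperbolic extensions of $F$ are plentiful \cite{BFH}. The closest analogues of the surface group examples come from subgroups $\Gamma\le\Out(F)$ which are \emph{convex cocompact}, meaning that their orbit maps to the free factor graph are quasi-isometric embeddings \cite{HH}. Dowdall and Taylor showed that $E_\Gamma$ is hyperbolic if $\Gamma$ is convex cocompact and purely atoroidal \cite{DT}; see Section \ref{sub:ext} for the definitions. No infinite order element of such a group preserves a proper free factor, so there are no invariant pieces of $F$ that a quasi-isometry could treat separately. This leads to the following question.

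\begin{question}\label{q}
Let $\Gamma\le\Out(F)$ be free, convex cocompact and purely atoroidal. Does every quasi-isometry of $E_\Gamma$ coarsely preserve the cosets of $F$? Is every quasi-isometry induced by a commensuration? Does $E_\Gamma$ have finite index in $\Comm(E_\Gamma)$?
\end{question}

We show that all three parts of Question \ref{q} have a negative answer, for $\Gamma$ of any given positive rank.

\subsection{Results}
The quasi-isometries that we construct are automorphisms of a Cayley graph, regarded as an unlabeled graph. They are indexed by the subsets of $\Z$, which form the group $(\Z/2)^{\Z}$ under symmetric difference.

\begin{theorem}\label{th:main}
Let $k\ge1$ and $N\ge 24k^2+7k+1$. There is a convex cocompact, purely atoroidal subgroup $\Gamma\le\Out(F_N)$, free of rank $k$, with the following property. There are a homomorphism $\epsilon\colon E_\Gamma\to\Z$ with $\epsilon(F)=\Z$, a locally finite Cayley graph $X$ of $E_\Gamma$, and automorphisms $\Phi_J$ of $X$ fixing the identity, one for each $J\subset\Z$, such that
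\begin{enumerate}
\item $\Phi_J\circ\Phi_{J'}=\Phi_{J\triangle J'}$ and $\epsilon\circ\Phi_J=\epsilon$,
\item $\Phi_J(gh)=\Phi_J(g)\,\Phi_{J-\epsilon(g)}(h)$ for all $g,h\in E_\Gamma$, and
\item if $J\ne\emptyset$, then $p(\Phi_J(F))$ is infinite.
\end{enumerate}
\end{theorem}

For the rest of the introduction, $\Gamma$ is a group provided by Theorem \ref{th:main}. The first two parts of Question \ref{q} are answered by the next statement.

\begin{theorem}[Uncountably many quasi-isometries]\label{th:qi}
The group $E_\Gamma$ is hyperbolic, and $\QI(E_\Gamma)$ contains a copy of $(\Z/2)^\Z$ in which no nontrivial element sends $F$ into a bounded neighborhood of a coset of $F$. In particular, the natural map $\Comm(E_\Gamma)\to\QI(E_\Gamma)$ is not surjective.
\end{theorem}

\begin{proof}
Hyperbolicity follows from Theorem \ref{th:DT} below. By (1), the assignment $J\mapsto\Phi_J$ defines a homomorphism $(\Z/2)^\Z\to\QI(E_\Gamma)$. A bounded neighborhood of a coset of $F$ has finite image under $p$. Hence (3) gives the assertion about $F$, and shows that the homomorphism is injective. Finally, the commensurator of a finitely generated group is countable.
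\end{proof}

Periodic sets $J$ answer the third part.

\begin{theorem}[Exponentially many fibrations]\label{th:comm}
For each $m\ge1$, the index $m$ subgroup $E_m=\epsilon^{-1}(m\Z)$ of $E_\Gamma$ has at least $2^m$ pairwise noncommensurable normal subgroups which are free of finite rank and have quotient isomorphic to $\Gamma$. Moreover, $(\Z/2)^m$ embeds in $\Out(E_m)$, and $E_\Gamma$ has infinite index in $\Comm(E_\Gamma)$.
\end{theorem}

\begin{proof}
There are $2^m$ sets $J$ with $J+m=J$. By (1) and (2), each of the corresponding maps $\Phi_J$ restricts to an automorphism of the group $E_m$. The normal subgroup $H=F\cap E_m$ has index $m$ in $F$, and $E_m/H\cong\Gamma$. Since $F$ lies in a bounded neighborhood of $H$, property (3) shows that $\Phi_J(H)$ is not commensurable with $H$ unless $J=\emptyset$. By (1), the $2^m$ subgroups $\Phi_J(H)$ are pairwise noncommensurable. Conjugation by an element of $E_\Gamma$ preserves $H$. So these $2^m$ automorphisms are distinct in $\Out(E_m)$, and they lie in distinct cosets of $E_\Gamma$ in $\Comm(E_\Gamma)$.
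\end{proof}

\begin{remark}
Farb and Mosher deduce from their computation that any finitely generated group quasi-isometric to one of their extensions is commensurable with it, up to a finite normal subgroup. We do not decide whether this weaker form of rigidity holds for extensions of free groups. Theorem \ref{th:qi} shows that it cannot be obtained by their route.
\end{remark}

The symmetries $\Phi_J$ come from a presentation of $E_\Gamma$ with two families of generators that satisfy the same relations but have different images under $p$. The device of gluing two pieces, with the roles of two projections interchanged on one of them, is due to Salter \cite{Salter}. He used it to build surface bundles over surfaces with exponentially many fibrations; those bundles are glued along sections and their fundamental groups contain $\Z^2$. Applying a symmetry to only part of a space is also a familiar source of large automorphism groups, as in the work of Haglund and Paulin \cite{HP}. Our task is to make these two devices compatible with convex cocompactness. For this we use high powers of automorphisms supported on overlapping free factors, as Taylor does in \cite{Taylor}, and a stretching estimate of the kind introduced in \cite{Mosher,BFH}.

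\subsection{Further applications}
The case $k=1$ of Theorem \ref{th:main} concerns free-by-cyclic groups. This class of groups was recently shown not to be quasi-isometrically rigid, by means of examples which are not hyperbolic \cite{FbC}. At the other extreme are the mapping tori of atoroidal, fully irreducible automorphisms. These are hyperbolic with Menger curve boundary \cite{KK}, and so have no cyclic splittings from which to build quasi-isometries. Nevertheless, Theorems \ref{th:qi} and \ref{th:comm} give the following.

\begin{corollary}\label{c:cyclic}
For every $N\ge32$ there is an atoroidal, fully irreducible $\varphi\in\Out(F_N)$ whose mapping torus $F_N\rtimes_\varphi\Z$ has uncountable quasi-isometry group and has infinite index in its abstract commensurator.
\end{corollary}

Following Margolis, Shepherd, Stark and Woodhouse \cite{MSSW}, a finitely generated group is \emph{graphically discrete} if, for every connected locally finite graph on which it acts geometrically, the automorphism group of the graph has a compact open normal subgroup.

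\begin{corollary}\label{c:discrete}
The groups $E_\Gamma$ of Theorem \ref{th:main}, and in particular the mapping tori of Corollary \ref{c:cyclic}, are not graphically discrete.
\end{corollary}

Indeed, an open subgroup of $\Aut(X)$ has countable index, so it contains some $\Phi_J$ with $J\neq\emptyset$. On the other hand, since $X$ is vertex transitive, each element of a compact normal subgroup is at bounded distance from the identity.

\section{Background}
Once a basis of a free group is fixed, we write $|w|$ for the length of an element $w$ and $\|\alpha\|$ for the cyclically reduced length of a conjugacy class $\alpha$. A word \emph{occurs} in another word if it or its inverse is a subword. It occurs in $\alpha$ if it occurs in some power of a cyclically reduced representative of $\alpha$.

\subsection{Convex cocompactness and Whitehead graphs}\label{sub:ext}
An outer automorphism of $F$ is \emph{atoroidal} if it has no periodic nontrivial conjugacy class, and \emph{fully irreducible} if it has no periodic conjugacy class of nontrivial proper free factors. A subgroup of $\Out(F)$ is \emph{purely atoroidal} if all of its infinite order elements are atoroidal.

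The \emph{free factor graph} $\FF$ has a vertex for each conjugacy class of nontrivial proper free factors of $F$, and its edges record inclusions. A finitely generated subgroup $\Gamma\le\Out(F)$ is \emph{convex cocompact} if an orbit map $\Gamma\to\FF$ is a quasi-isometric embedding. Every infinite order element of such a group is fully irreducible. We use the main theorem of \cite{DT}.

\begin{theorem}[Dowdall--Taylor]\label{th:DT}
If $\Gamma\le\Out(F)$ is convex cocompact and purely atoroidal, then $E_\Gamma$ is hyperbolic.
\end{theorem}

The \emph{Whitehead graph} of a set of conjugacy classes with respect to a basis $\B$ has vertex set $\B^{\pm1}$. It has an edge joining $b^{-1}$ to $c$ whenever the word $bc$ occurs in one of the classes. We call a graph \emph{$2$--connected} if it is connected and has no cut vertex. This property is preserved by adding a vertex with two distinct neighbors in the graph. For the next result, see \cite{Whitehead,Stallings}.

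\begin{lemma}[Whitehead]\label{lem:whitehead}
If two nontrivial conjugacy classes are represented in a common proper free factor, then their Whitehead graph is not $2$--connected with respect to any basis.
\end{lemma}

\subsection{Fully irreducible automorphisms}\label{sub:iwip}
Let $A$ be a free group with a finite basis $\A$ of size at least $3$, and let $\psi\in\Aut(A)$ represent an atoroidal, fully irreducible outer class. Denote its attracting and repelling laminations by $\Lambda^+$ and $\Lambda^-$. We regard their leaves as bi-infinite reduced words in $\A$, and call a finite subword of a leaf a \emph{leaf segment}. We need the following facts.

\begin{enumerate}
\item[(F1)] Every letter of $\A$ is a leaf segment of $\Lambda^\pm$, and each leaf segment occurs in every sufficiently long leaf segment of the same lamination. The laminations $\Lambda^+$ and $\Lambda^-$ are distinct, and each has virtually cyclic stabilizer in $\Out(A)$ \cite{BFH}.

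\item[(F2)] The action of $\psi$ on the space of projective geodesic currents has uniform north--south dynamics. Its attracting and repelling points $\mu^+$ and $\mu^-$ have supports $\Lambda^+$ and $\Lambda^-$ \cite{Martin,Uyanik}. In particular, if $1\ne a\in A$, then any given leaf segment of $\Lambda^{\pm}$ occurs in $\psi^{\pm n}(a)$ for all large $n$.

\item[(F3)] There are $c>0$ and $\rho>1$ such that
$$|a|\le c\rho^{-n}\big(|\psi^n(a)|+|\psi^{-n}(a)|\big)$$
for all $a\in A$ and $n\ge0$. This is the hyperbolicity of $\psi$ \cite{Brinkmann}, iterated.

\item[(F4)] There is $D$ such that, for all $a\in A$ and $n\ge1$, the element $\psi^{\pm n}(a)$ is a product of at most $Dn|a|$ leaf segments of $\Lambda^\pm$.
\end{enumerate}

To see (F4), it is enough to treat $\psi^n(a)$ for $a\in\A$. Let $f$ be a train track representative \cite{BH}. On loops based at a vertex, $\psi$ is given by $\omega\mapsto\nu f(\omega)\bar\nu$ for a fixed edge path $\nu$. Thus $\psi^n(a)$ is represented by a concatenation of $O(n)$ paths of the form $f^j(e)$, with $e$ an edge. Each of these paths lies in a leaf. By bounded cancellation \cite{Cooper}, it becomes a leaf segment in the basis $\A$ after boundedly many letters are removed from its ends, and single letters are leaf segments by (F1).

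We also use three existence theorems.

\begin{theorem}\label{th:existence}
Let $A$ be a free group of finite rank at least $3$.
\begin{enumerate}
\item \textup{(Clay--Pettet \cite{CP})} Some atoroidal, fully irreducible element of $\Out(A)$ acts trivially on $H_1(A;\Z)$.
\item \textup{(Kapovich--Lustig \cite{KL})} If two atoroidal, fully irreducible elements generate a group which is not virtually cyclic, then suitable positive powers of them generate a free group of rank $2$ whose nontrivial elements are all atoroidal and fully irreducible.
\item \textup{(Levitt--Lustig \cite{LL})} Every element of $\Out(A)$ has a representative which acts on $\partial A$ with north--south dynamics.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{th:main}}
We first choose the automorphisms that will be raised to high powers. Next we define $\Gamma$ and prove that it is convex cocompact. The maps $\Phi_J$ are then read off from a presentation of $E_\Gamma$.

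\begin{lemma}\label{lem:psi}
Let $A$ be free on a finite set $\A$ of size at least $3$, let $f,h\in\A$ be distinct, and let $M\ge1$. There is an atoroidal, fully irreducible $\psi\in\Aut(A)$, acting trivially on $H_1(A;\Z)$, with the following properties.
\begin{enumerate}
\item Every reduced word of length $2M$ without $f^{\pm1}$ is a leaf segment of $\Lambda^+$, and every reduced word of length $2M$ without $h^{\pm1}$ is a leaf segment of $\Lambda^-$.
\item There are distinct $r_+,r_-\in\A^{\pm1}$ such that, for each $1\neq a\in A$ and all large $n$, the reduced word $\psi^{\pm n}(a)$ begins with $r_\pm$ and ends with $r_\pm^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\theta$ as in Theorem \ref{th:existence}(1). By (F1), the words that separate consecutive letters $f^{\pm1}$ in leaves of its two laminations have bounded length. Choose a cyclically reduced word $w$ which is longer than this bound, is not a proper power, does not involve $f$, and contains every reduced word of length $2M$ without $f^{\pm1}$.

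Let $\eta$ send $f$ to $fw^m$ and fix the rest of $\A$. When $\eta$ is applied to a leaf, no letter $f^{\pm1}$ cancels. The word between a letter $f$ and the next letter $f^{\pm1}$ changes from $u$ to either $w^mu$ or $w^muw^{-m}$. In the second case $u$ is nontrivial and shorter than $w$, so it does not commute with $w$. In both cases the new word contains $w$ once $m$ is large. Thus $w$ is a leaf segment of both laminations of $\theta_1=\eta\theta\eta^{-1}$. Define $\theta_2$ in the same way, with $h$ in place of $f$.

If $\langle\theta_1,\theta_2\rangle$ is virtually cyclic, then $\theta_1$ and $\theta_2$ have the same pair of laminations, and $\theta_1$ satisfies (1). Otherwise, by (F1), the four currents $\mu^\pm_1,\mu^\pm_2$ are distinct. By Theorem \ref{th:existence}(2), the product $\theta_1^j\theta_2^j$ is atoroidal and fully irreducible for arbitrarily large $j$. By (F2), for large $j$ it maps a given small closed neighborhood of $\mu_1^+$ into itself, so its attracting current lies in that neighborhood. Likewise its repelling current is close to $\mu_2^-$. Giving positive weight to a word is an open condition on currents, so $\theta_1^j\theta_2^j$ satisfies (1) for suitable $j$. It acts trivially on homology.

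Now choose a representative $\psi$ of the resulting outer class which has north--south dynamics on $\partial A$, with attracting point $\xi_+$ and repelling point $\xi_-$. After conjugating $\psi$ by an inner automorphism, the line from $\xi_-$ to $\xi_+$ passes through the identity. The first letters $r_\pm$ of $\xi_\pm$ are then distinct. If $a\neq1$, the point $a^\infty$ is not fixed by $\psi$, because $\psi$ is atoroidal. Hence $\psi^{\pm n}(a)^\infty\to\xi_\pm$. A nontrivial element $b$ has the same first letter as $b^\infty$, so applying this to $a$ and $a^{-1}$ proves (2).
\end{proof}

We now describe the construction. Let $I=\{1,\dots,k\}\times\{0,1\}$. We write its elements as $i0$ and $i1$, and let $u\mapsto u^*$ be the involution exchanging $i0$ and $i1$. Let $\ZZ$ be an alphabet with $N-4k$ letters, among them the $24k^2+3k+1$ letters
$$z,\qquad f_i,\ g_i,\ h_i\quad(1\le i\le k),\qquad e_{uv},\ e'_{uv},\ f_{uv},\ g_{uv},\ g'_{uv},\ h_{uv}\quad(u,v\in I).$$
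The \emph{standard basis} of $F$ is $\ZZ\cup\{x_u,y_u:u\in I\}$. Lengths are measured in this basis unless a subscript indicates another one. We abbreviate
$$\be_{uv}=e_{uv}e'_{uv},\qquad \bg_{uv}=g_{uv}g'_{uv}.$$
Let $\sigma$ be the involution of $F$ given by
\begin{gather*}
x_u\leftrightarrow y_{u^*},\qquad f_i\leftrightarrow h_i,\qquad g_i\leftrightarrow g_i^{-1},\\
f_{uv}\leftrightarrow h_{v^*u^*},\qquad e_{uv}\leftrightarrow (e'_{v^*u^*})^{-1},\qquad g_{uv}\leftrightarrow (g'_{v^*u^*})^{-1},
\end{gather*}
and fixing $z$ and any unnamed letters. It preserves lengths, and it sends $\be_{uv}$ to $\be_{v^*u^*}^{-1}$ and $\bg_{uv}$ to $\bg_{v^*u^*}^{-1}$.

For each $i$, let $\C_i$ consist of the following $8k+2$ elements:
\begin{align*}
P_i&=f_ix_{i0}, & U_{uv}&=x_u^{-1}\be_{uv}x_vf_{uv}x_u &&(u\in\{i0,i1\},\ v\in I),\\
Q_i&=f_iy_{i0}g_i^{-1}, & V_{uv}&=f_{uv}y_u\bg_{uv}^{-1} &&(u\in I,\ v\in\{i0,i1\}).
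\end{align*}
Set
$$\NN_i=\{e_{i0,i0},\,g_{i0,i0}\}\cup\{e_{i1,v},\,g_{v,i1}:v\in I\},\qquad \A_i=\ZZ\setminus\NN_i,$$
and let $A_i=\langle\A_i\rangle$ and $C_i=\langle\C_i\rangle$. By the \emph{syllables} of an element of a free product we mean the terms of its normal form. For a conjugacy class we use the cyclically reduced normal form.

\begin{lemma}\label{lem:basis}
The set $\B_i=\A_i\cup\C_i$ is a basis of $F$, so that $F=A_i*C_i$. Up to inversion, each of the elements
\begin{equation}\label{eq:list}
P_i,\qquad Q_i,\qquad V_{v,i0},\qquad V_{v,i1},\qquad U_{i1,v},\qquad P_iU_{i0,v}P_i^{-1}\qquad(v\in I)
\end{equation}
is a syllable of the conjugacy class of $zs$ for some $s\in\NN_i$. None of these classes meets $A_i$ or $C_i$.
\end{lemma}

\begin{proof}
For $v\neq i0$ we have the following normal forms, in which the $C_i$--syllable is bracketed:
\begin{align*}
x_{i0}&=f_i^{-1}[P_i], & x_v&=\be_{i0,v}^{-1}f_i^{-1}\,[P_iU_{i0,v}P_i^{-1}]\,f_if_{i0,v}^{-1},\\
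y_{i0}&=f_i^{-1}[Q_i]\,g_i, & y_v&=f_{v,i0}^{-1}\,[V_{v,i0}]\,\bg_{v,i0}.
\end{align*}
The letters of $\NN_i$ are then recovered from
\begin{equation}\label{eq:new}
e_{uv}=x_uU_{uv}x_u^{-1}f_{uv}^{-1}x_v^{-1}(e'_{uv})^{-1},\qquad g_{uv}=V_{uv}^{-1}f_{uv}y_u(g'_{uv})^{-1}.
\end{equation}
So $\B_i$ generates $F$. It has $(N-4k)-(4k+2)+(8k+2)=N$ elements, and is therefore a basis.

For $s=e_{uv}$ or $s=g_{uv}$ in $\NN_i$, substitute the four normal forms into \eqref{eq:new}. The letters $z$ and $f_{uv}$ each appear exactly once in the resulting expression for $zs$, so the $A_i$--syllables containing them are nontrivial. It follows that the $C_i$--syllables of $zg_{uv}$ are $V_{uv}^{-1}$ and the bracket of $y_u$. Those of $ze_{i0,i0}$ are $P_iU_{i0,i0}P_i^{-1}$ and $P_i^{-1}$. Those of $ze_{i1,v}$ are the bracket of $x_{i1}$, the letter $U_{i1,v}$, and the inverses of the brackets of $x_{i1}$ and $x_v$. This accounts for all of \eqref{eq:list}.
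\end{proof}

Let $\Theta_i$ be the labeled graph with three distinguished vertices $o,o_{i0},o_{i1}$ that is made of
\begin{itemize}
\item an edge labeled $x_u$ from $o_u$ to $o$, for $u\in\{i0,i1\}$,
\item an edge labeled $f_i$ from $o$ to $o_{i0}$, and a path labeled $y_{i0}g_i^{-1}$ from $o_{i0}$ to $o$,
\item a loop at $o_u$ labeled $\be_{uv}x_vf_{uv}$ for each $U_{uv}\in\C_i$, and
\item a loop at $o$ labeled $f_{uv}y_u\bg_{uv}^{-1}$ for each $V_{uv}\in\C_i$.
\end{itemize}
The labels leaving any vertex are distinct. Thus $\Theta_i$ immerses in the rose of the standard basis, and $\pi_1(\Theta_i,o)=C_i$. Note that every immersed circuit in $\Theta_i$ reads some letter $x_u^{\pm1}$ or $y_u^{\pm1}$.

\begin{lemma}\label{lem:disjoint}
No nontrivial conjugacy class meets two of the $2k$ subgroups $C_1,\dots,C_k$, $\sigma(C_1),\dots,\sigma(C_k)$.
\end{lemma}

\begin{proof}
Let $w$ be the label of an immersed circuit in $\Theta_i$. If the circuit crosses one of the loops in the list above, then $w$ involves a letter $e_{uv}$ with $u\in\{i0,i1\}$ or a letter $g_{uv}$ with $v\in\{i0,i1\}$. Otherwise the circuit lies in the union of the three paths between $o$ and $o_{i0}$, and $w$ involves $f_i$ or $g_i$. None of these letters appears in $\Theta_j$ for $j\ne i$. This handles the pair $C_i,C_j$, and hence also $\sigma(C_i),\sigma(C_j)$.

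Suppose now that $w$ is also conjugate into $\sigma(C_j)$, where possibly $j=i$. The graph $\Theta_j$ has no letters $h_l$ or $h_{uv}$, so $w$ has no letters $f_l$ or $f_{uv}$. This forces $w$ to be conjugate to a power of $x_{i0}^{-1}y_{i0}g_i^{-1}$. By the same argument applied to $\sigma(w)$, it is conjugate to a power of $\sigma(x_{j0}^{-1}y_{j0}g_j^{-1})=y_{j1}^{-1}x_{j1}g_j$. These two conclusions are incompatible.
\end{proof}

By bounded cancellation, if a long power of $zs$ occurs in a conjugacy class in the standard basis, then a long power of its cyclically reduced form occurs in the basis $\B_i$. So Lemma \ref{lem:basis} allows us to fix $M\geq 1$ and finite sets $W_i\subset A_i\setminus\{1\}$ with the following property.
\begin{itemize}
\item[$(*)$] Suppose that $(zs)^M$ occurs in $\alpha$ for every $s\in\NN_i$. Then, up to inversion, each element of \eqref{eq:list} is a $C_i$--syllable of $\alpha$ whose two neighboring syllables belong to $W_i$.
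\end{itemize}

Apply Lemma \ref{lem:psi} to the basis $\A_i$, the letters $f_i,h_i$ and this $M$. We obtain $\psi_i\in\Aut(A_i)$ with laminations $\Lambda_i^\pm$. Let $\Psi_i\in\Aut(F)$ be $\psi_i$ on $A_i$ and the identity on $C_i$. Let $\Pi_i$ be the involution of $F$ which is the identity on $A_i$ and permutes $\C_i$ by
$$P_i\leftrightarrow Q_i,\qquad U_{uv}\leftrightarrow V_{v^*u^*}.$$
It commutes with $\Psi_i$. For a large integer $n$, define
$$\varphi_i=\sigma\,\Pi_i\,\Psi_i^{2n}\qquad(1\le i\le k),$$
and let $\Gamma\le\Out(F)$ be generated by the classes of $\varphi_1,\dots,\varphi_k$. All of the choices made so far are independent of $n$. We record the identity
\begin{equation}\label{eq:reverse}
\sigma\varphi_i^{-1}\sigma=\sigma\,\Pi_i\,\Psi_i^{-2n},
\end{equation}
which lets us treat $\varphi_i$ and $\varphi_i^{-1}$ in the same way.

Let $T$ be the free group on symbols $t_1,\dots,t_k$. It acts on $F$ by $t_i\mapsto\varphi_i$. To each $\tau\in\{t_1^{\pm1},\dots,t_k^{\pm1}\}$ we attach a graph, a lamination and a set of letters:
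$$(\Theta_\tau,\Lambda_\tau,\NN_\tau)=
\begin{cases}
(\Theta_i,\ \Lambda_i^-,\ \NN_i)&\text{if }\tau=t_i,\\
(\sigma\Theta_i,\ \sigma\Lambda_i^+,\ \sigma\NN_i)&\text{if }\tau=t_i^{-1}.
\end{cases}$$
The $2k$ sets $\NN_\tau^{\pm1}$ are pairwise disjoint, and the letters used by $\Lambda_\tau$ are exactly those of $\ZZ^{\pm1}\setminus\NN_\tau^{\pm1}$. By Lemma \ref{lem:psi}(1), the word $(zs)^M$ is therefore a leaf segment of $\Lambda_\tau$ whenever $s\in\NN_{\tau'}$ and $\tau'\neq\tau$.

\begin{lemma}[All but one direction stretches]\label{lem:stretch}
There is $K>1$ such that the following hold for all large $n$ and all nontrivial conjugacy classes $\alpha$.
\begin{enumerate}
\item There is at most one $\tau\in\{t_1^{\pm1},\dots,t_k^{\pm1}\}$ with $\|\tau\alpha\|\le K\|\alpha\|$.
\item If $K\|\tau\alpha\|\le\|\alpha\|$, then $(zs)^M$ occurs in $\alpha$ for all $\tau'\ne\tau$ and all $s\in\NN_{\tau'}$.
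\end{enumerate}
\end{lemma}

\begin{proof}
Call a reduced word in the standard basis a \emph{$\tau$--word} if it is a leaf segment of $\Lambda_\tau$ or the label of an immersed path in $\Theta_\tau$. By (F1), there is $R$ such that every leaf segment of $\Lambda_\tau$ of length $R$ contains, up to inversion, all the words $(zs)^M$ named in (2).

After increasing $R$, no word of length $R$ is both a $\tau$--word and a $\tau'$--word with $\tau\ne\tau'$. Indeed, a long leaf segment of $\Lambda_\tau$ uses a letter of $\NN_{\tau'}^{\pm1}$, so it is not a leaf segment of $\Lambda_{\tau'}$. A long immersed path in either graph reads some $x_u^{\pm1}$ or $y_u^{\pm1}$, so its label is not a leaf segment of either lamination. Finally, a long word read in both graphs gives an immersed circuit in their fiber product, contrary to Lemma \ref{lem:disjoint}.

Choose $L\ge1$ so that lengths in the standard basis and in each $\B_i$ differ by a factor of at most $L$, and set $K=4L^2$. Both assertions are unchanged when $\alpha$ is replaced by a power. We claim that if $n$ is large and $\|\tau\alpha\|\le K\|\alpha\|$, then the following holds after replacing $\alpha$ by any sufficiently high power: the cyclic word $\alpha$ is a concatenation of at most $\|\alpha\|/(2R)$ $\tau$--words, and those among them which are not leaf segments of $\Lambda_\tau$ have total length at most $2L^2\|\tau\alpha\|$.

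\begin{proof}[Proof of claim]
By \eqref{eq:reverse} it suffices to treat $\tau=t_i$. Let $w$ represent $\alpha$ and be cyclically reduced in the basis $\B_i$. Having passed to a high power, we may assume that
\begin{equation}\label{eq:power}
|\Psi_i^{2n}(w)|_{\B_i}\le 2\|\Psi_i^{2n}(\alpha)\|_{\B_i}\le 2L\|\tau\alpha\|.
\end{equation}
Let $a_1,\dots,a_m$ be the $A_i$--syllables of $w$. Those of $\Psi_i^{2n}(w)$ are the elements $\psi_i^{2n}(a_j)$. Applying (F3) to each $\psi_i^n(a_j)$ gives
$$\Sigma:=\sum_j|\psi_i^n(a_j)|\le c\rho^{-n}\big(|w|_{\B_i}+|\Psi_i^{2n}(w)|_{\B_i}\big)\le c\rho^{-n}L(1+2K)\|\alpha\|.$$
By (F4), the element $a_j=\psi_i^{-n}(\psi_i^n(a_j))$ is a product of at most $Dn|\psi_i^n(a_j)|$ leaf segments of $\Lambda_i^-$. Also, $w$ has at most $m+1\le\Sigma+1$ syllables in $C_i$. So $w$ is a product of at most $(Dn+1)\Sigma+1$ elements, each of which is a leaf segment or one of the $C_i$--syllables. Since $n\rho^{-n}\to0$, we have $(Dn+1)\Sigma\le\|\alpha\|/(4R)$ for all $n$ beyond a bound independent of $\alpha$. We may also assume that $\|\alpha\|\geq 4R$.

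Write each factor as a reduced word in the standard basis and cyclically reduce the product. What remains of each factor is a subword of it, and hence a $\tau$--word. This gives the required decomposition. The $C_i$--syllables of $w$ are also those of $\Psi_i^{2n}(w)$, so by \eqref{eq:power} their total length in the standard basis is at most $2L^2\|\tau\alpha\|$.
\end{proof}

If (1) failed for $\tau\ne\tau'$, the common refinement of the two decompositions would have at most $\|\alpha\|/R$ pieces. One of them would have length at least $R$, contrary to the choice of $R$. In the situation of (2), the leaf segments in the decomposition have total length at least $\|\alpha\|/2$. So one of them has length at least $R$, and it contains the required words.
\end{proof}

We regard $T$ as a tree in which $\gamma$ is adjacent to $t_i^{\pm1}\gamma$, so that right multiplications are isometries. For a nontrivial conjugacy class $\alpha$, define $\ell_\alpha(\gamma)=\|\gamma\alpha\|$, and call a vertex at which $\ell_\alpha$ is minimal a \emph{center} of $\alpha$. If $\gamma_0,\gamma_1,\gamma_2,\dots$ is a geodesic starting at a center, then $\ell_\alpha(\gamma_0)\le\ell_\alpha(\gamma_1)$. Lemma \ref{lem:stretch}(1) and induction give
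\begin{equation}\label{eq:growth}
\ell_\alpha(\gamma_{j+1})>K\,\ell_\alpha(\gamma_j)\qquad(j\ge1).
\end{equation}

\begin{lemma}\label{lem:centers}
For all large $n$, if two nontrivial conjugacy classes $\alpha$ and $\beta$ are represented in a common proper free factor, then any center of $\alpha$ is within distance $4$ of any center of $\beta$.
\end{lemma}

\begin{proof}
Suppose that $\gamma_0,\dots,\gamma_m$ is a geodesic from a center of $\alpha$ to a center of $\beta$, with $m\ge5$. By \eqref{eq:growth},
$$K\ell_\alpha(\gamma_1)<\ell_\alpha(\gamma_2)\qquad\text{and}\qquad K\ell_\beta(\gamma_4)<\ell_\beta(\gamma_3).$$
We use only these two inequalities, which are symmetric under reversing the segment $\gamma_1,\dots,\gamma_4$ and exchanging $\alpha$ with $\beta$. So we may assume that $\gamma_3=t_i\gamma_2$. By Lemma \ref{lem:stretch}(2), the word $(zs)^M$ occurs in $\gamma_2\alpha$ for all $s\in\NN_i$, and in $\gamma_3\beta$ for all $s\in\sigma\NN_i$. Hence $(*)$ applies to both $\gamma_2\alpha$ and $\sigma(\gamma_3\beta)$.

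Consider the classes
$$\alpha'=\Psi_i^n(\gamma_2\alpha)\qquad\text{and}\qquad\beta'=\Psi_i^n(\gamma_2\beta)=\Psi_i^{-n}\,\Pi_i\,\sigma(\gamma_3\beta).$$
They are represented in a common proper free factor. We show that their Whitehead graph with respect to $\B_i$ is $2$--connected, which contradicts Lemma \ref{lem:whitehead}. The lower bound on $n$ will depend only on $\psi_i$ and the finite set $W_i$.

By $(*)$, each element of \eqref{eq:list} is, up to inversion, a syllable of $\alpha'$ with neighbors in $\psi_i^n(W_i)$. Likewise its image under $\Pi_i$ is a syllable of $\beta'$ with neighbors in $\psi_i^{-n}(W_i)$. By (F2) and Lemma \ref{lem:psi}(1), these neighboring syllables contribute the complete graphs on $(\A_i\setminus\{f_i\})^{\pm1}$ and on $(\A_i\setminus\{h_i\})^{\pm1}$. So the subgraph spanned by $\A_i^{\pm1}$ is $2$--connected.

Let $r_\pm$ be the letters given by Lemma \ref{lem:psi}(2). Each of $P_i$ and $Q_i$ belongs both to the list \eqref{eq:list} and to its image under $\Pi_i$. Hence each of the four vertices $P_i^{\pm1},Q_i^{\pm1}$ is adjacent to both $r_+$ and $r_-$, and we may add these vertices while preserving $2$--connectivity.

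Finally, let $Y$ be any other element of $\C_i$. Either $Y$ or $P_iYP_i^{-1}$ belongs to \eqref{eq:list}, so $\alpha'$ joins each of $Y^{\pm1}$ to $r_+$ or to $P_i^{-1}$. Either $Y$ or $Q_iYQ_i^{-1}$ belongs to the image of \eqref{eq:list}, so $\beta'$ joins each of $Y^{\pm1}$ to $r_-$ or to $Q_i^{-1}$. Thus each remaining vertex has two distinct neighbors in the subgraph already built, and the whole graph is $2$--connected.
\end{proof}

It remains to assemble these lemmas and to exhibit the symmetries.

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $n$ large enough for Lemmas \ref{lem:stretch} and \ref{lem:centers}. By \eqref{eq:growth}, each function $\ell_\alpha$ is proper on $T$. So no nontrivial element of $T$ fixes a nontrivial conjugacy class. Hence $T\to\Gamma$ is an isomorphism and $\Gamma$ is purely atoroidal.

For each vertex $B$ of $\FF$, choose a nontrivial class $\alpha_B$ represented in $B$ and a center $\pi(B)$ of $\alpha_B$. By Lemma \ref{lem:centers}, the map $\pi$ from the vertices of $\FF$ to $T$ is $4$--Lipschitz. For $\gamma\in T$, the vertex $\pi(B)\gamma$ is a center of $\gamma^{-1}\alpha_B$, so it is within distance $4$ of $\pi(\gamma^{-1}B)$. Therefore
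$$4\,d_\FF(B,\gamma^{-1}B)\ \ge\ |\gamma|-2|\pi(B)|-4.$$
Since orbit maps are Lipschitz, $\Gamma$ is convex cocompact.

As $\Gamma$ is free, $E_\Gamma=F\rtimes T$. It is generated by the standard basis and the $t_i$, subject to the relations $t_iwt_i^{-1}=\varphi_i(w)$ for $w\in\B_i$. Put $t_u=t_i$ for $u\in\{i0,i1\}$. The relations coming from $\A_i$ are
\begin{equation}\label{eq:R0}
t_i\,w\,t_i^{-1}=\sigma\psi_i^{2n}(w)\qquad(w\in\A_i),
\end{equation}
where the right side is a word in $\ZZ$. Those coming from the sets $\C_i$ are, for all $i$ and all $u,v\in I$,
\begin{align}
t_i(f_ix_{i0})t_i^{-1}&=h_ix_{i1}g_i, &
t_u(x_u^{-1}\be_{uv}x_vf_{uv}x_u)t_u^{-1}&=h_{uv}x_v\bg_{uv},\label{eq:Rx}\\
t_i(f_iy_{i0}g_i^{-1})t_i^{-1}&=h_iy_{i1}, &
t_v(f_{uv}y_u\bg_{uv}^{-1})t_v^{-1}&=y_v^{-1}\be_{uv}^{-1}y_uh_{uv}y_v.\label{eq:Ry}
\end{align}
Replace the generators $x_u$ and $y_u$ by
$$a_u=t_ux_u^{-1}\qquad\text{and}\qquad b_u=y_u^{-1}.$$
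Then \eqref{eq:Rx} and \eqref{eq:Ry} are equivalent, respectively, to
\begin{align}
t_if_ia_{i0}^{-1}&=h_ia_{i1}^{-1}t_ig_i, &
a_u\be_{uv}a_v^{-1}t_vf_{uv}a_u^{-1}&=h_{uv}a_v^{-1}t_v\bg_{uv},\label{eq:Ra}\\
t_if_ib_{i0}^{-1}&=h_ib_{i1}^{-1}t_ig_i, &
b_u\be_{uv}b_v^{-1}t_vf_{uv}b_u^{-1}&=h_{uv}b_v^{-1}t_v\bg_{uv}.\label{eq:Rb}
\end{align}
So $E_\Gamma$ has the presentation with generators $\ZZ\cup\{t_i\}\cup\{a_u,b_u\}$ and relations \eqref{eq:R0}, \eqref{eq:Ra} and \eqref{eq:Rb}. Let $X$ be the corresponding Cayley graph.

Let $\epsilon$ be the exponent sum of $z$ in these generators. It respects \eqref{eq:R0}, because $\psi_i$ acts trivially on homology and $\sigma$ preserves the exponent sum of $z$. The letter $z$ does not appear in \eqref{eq:Ra} or \eqref{eq:Rb}. Hence $\epsilon$ is a homomorphism $E_\Gamma\to\Z$, and $\epsilon(F)=\Z$.

Define the \emph{level} of a letter in a word to be the value of $\epsilon$ on the prefix preceding it. Given $J\subset\Z$, let $\Phi_J$ act on words by exchanging $a_u^{\pm1}$ with $b_u^{\pm1}$, for every $u$, at exactly those positions whose level lies in $J$. This does not change the level of any letter. Since $\epsilon(a_u)=\epsilon(b_u)=0$, it takes a cancelling pair of letters to a cancelling pair. A relator \eqref{eq:R0} inserted anywhere in a word is left unchanged, as it contains no $a_u$ or $b_u$. All letters of an inserted relator \eqref{eq:Ra} or \eqref{eq:Rb} have the same level, so it is either left unchanged or turned into the corresponding relator of the other family. None of these insertions affects the levels of the other letters.

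It follows that $\Phi_J$ descends to a map $E_\Gamma\to E_\Gamma$. This map is an involution which fixes the identity and takes edges of $X$ to edges, so it is an automorphism of $X$. Properties (1) and (2) already hold for words.

Finally, suppose that $j\in J$, and fix $u\in I$. For each $m\geq 1$, the element $z^jx_u^m=z^j(a_u^{-1}t_u)^m$ belongs to $F$, and
$$\Phi_J(z^jx_u^m)=z^j(b_u^{-1}t_u)^m=z^j(y_ut_u)^m.$$
The image of this element under $p$ is $t_u^m$. This proves (3).
\end{proof}

\end{document}
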